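# The Turán Number of the Four-Cycle in a Random Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For graphs $G$ and $H$, let $\mathrm{ex}(G,H)$ be the largest number of edges in an $H$-free subgraph of $G$. A problem of Babai, Simonovits and Spencer asks for $\mathrm{ex}(G(n,1/2),C_4)$. Balogh and Wagner proved the upper bound $0.472\,n^{3/2}$. We solve the problem asymptotically by showing that, with high probability,
$$\mathrm{ex}(G(n,1/2),C_4)=(1/4+o(1))\,n^{3/2}.$$
We also find the leading constant for sparse random graphs. If $n^{-1/3}\log^4n\ll p\ll1$, then with high probability
$$\mathrm{ex}(G(n,p),C_4)=(\alpha+o(1))\sqrt p\,n^{3/2},$$
where $\alpha=\sqrt\theta\,e^{-3\theta/2}=0.2781\ldots$ and $\theta$ is the positive root of $2e^\theta=3\theta+2$.

## 1 Introduction

For graphs $G$ and $H$, let $\mathrm{ex}(G,H)$ be the largest number of edges in a subgraph of $G$ with no copy of $H$. The choice $G=K_n$ gives the Turán number $\mathrm{ex}(n,H)$, and the binomial random graph $G=G(n,p)$ gives the random Turán problem. For non-bipartite $H$ this problem is well understood. Conlon and Gowers [9] and Schacht [17] proved that, above the natural threshold for $p$, the answer is $(1+o(1))\,p\cdot\mathrm{ex}(n,H)$ with high probability (w.h.p.).

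Much less is known for bipartite $H$, even for $C_4$. Erdős, Rényi and Sós [11] and Brown [6] showed that
$$\mathrm{ex}(n,C_4)=(1/2+o(1))\,n^{3/2}.\tag{1}$$
The corresponding question for $G(n,1/2)$ goes back to Babai, Simonovits and Spencer [1]; see [2, Section 1]. By (1), the leading constant lies between $1/4$ and $1/2$. Balogh and Wagner [2] lowered the upper bound to $0.472$, which is the best bound we know of.

For smaller $p$, the problem was studied by Füredi [12], by Kohayakawa, Kreuter and Steger [15], and by Morris and Saxton [16]. The last of these papers shows that w.h.p.
$$\mathrm{ex}(G(n,p),C_4)=\Theta(\sqrt p\,n^{3/2})\qquad\text{for }p\ge n^{-1/3}\log^4n.\tag{2}$$
This formula fails for $n^{-2/3}\le p\ll n^{-1/3}$, where the left side is $\Omega(n^{4/3})$.

Recently Yang [18] proved that there are $2^{(1+o(1))\mathrm{ex}(n,C_4)}$ labelled $C_4$-free graphs on $n$ vertices, and extended this to $K_{2,t}$ and $K_{3,3}$ using containers with deferred constraints [19]. These papers are the closest to ours in spirit, and we claim no priority for the idea of keeping the constraints that survive inside a container. We do not use their results. For $G(n,1/2)$, a union bound based on this enumeration gives only the trivial constant $1/2$.

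A path count related to ours appears in the bound on $\mathrm{ex}(n,C_6)$ of Das, Islam, Mohapatra and Sen [10], which builds on work of Füredi, Naor and Verstraëte [13]. In a $C_6$-free graph, two vertices may be joined by several short paths. Their argument compensates by weighting paths according to data on directed edges, so that each pair of ends receives limited total weight. The AM–GM inequality and convexity then reduce the weighted count to a sum over vertices. One step of our proof uses a similar weighted count in containers of $C_4$-free graphs, where two vertices have about $1/p$ common neighbours. Our weights come from a partition of each neighbourhood rather than an orientation, and their maximum-cut estimate is not needed.

In this paper, we answer the question of Babai, Simonovits and Spencer, and we find the constant in (2) when $p\to0$. Fixed values $p<1/2$ remain open.

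**Theorem 1.** *The following hold with high probability.*

*(a) If $1/2\le p\le1$, then*
$$\mathrm{ex}(G(n,p),C_4)=(p/2+o(1))\,n^{3/2}.$$

*(b) If $p\to0$ and $pn^{1/3}/\log^4n\to\infty$, then*
$$\mathrm{ex}(G(n,p),C_4)=(\alpha+o(1))\sqrt p\,n^{3/2},$$
*where $\alpha=\sqrt\theta\,e^{-3\theta/2}=0.2781\ldots$ and $\theta=0.7626\ldots$ is the positive root of $2e^\theta=3\theta+2$.*

## 2 Preliminaries

We identify a graph with its edge set when convenient. We write $N(v)$ and $d_v$ for the neighbourhood and degree of a vertex $v$. For a graph $F$, let $e(F)$ be its number of edges and $\nu(F)$ its matching number. The random graph $F_p$ keeps each edge of $F$ independently with probability $p$.

A *cherry* $uxv$ is a path of length two with centre $x$ and ends $u,v$. Given a set $P$ of cherries, a four-cycle is *exceptional* if it contains no member of $P$.

Define
$$\sigma(F)=\sum_{v\in V(F)}\sqrt{d_v},\qquad \kappa(p)=\sup_F\frac{\mathbb E\,\nu(F_p)}{\sigma(F)},$$
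where $F$ ranges over finite graphs with at least one edge. A matching covers only non-isolated vertices, so $2\,\mathbb E\,\nu(F_p)\le\sum_v\min\{1,pd_v\}$. Hence $\kappa(p)\le\sqrt p/2$.

We need three known results. The first is Theorem A of Campos and Samotij, applied to the hypergraph of four-cycles of a graph.

**Lemma 1 ([7]).** *Let $\Gamma$ be a graph and $0<q\le1/128$. There is a family $\mathcal S$ of subgraphs of $\Gamma$, each with at most $128q\,e(\Gamma)$ edges, and a graph $f(S)\subseteq\Gamma$ for each $S\in\mathcal S$, such that:*

*(a) every $C_4$-free $G\subseteq\Gamma$ satisfies $S\subseteq G\subseteq f(S)$ for some $S\in\mathcal S$;*

*(b) for each $S\in\mathcal S$ there is a family $\mathcal C$ of sets of at least two edges of $f(S)$ such that every four-cycle of $f(S)$ contains a member of $\mathcal C$, and $\sum_{E\in\mathcal C}q^{|E|}\le q\,e(f(S))$.*

The second is the inequality of Boucheron, Lugosi and Massart for self-bounding functions. It applies because deleting an edge lowers $\mathrm{ex}(\cdot,C_4)$ by at most one, and does so only if the edge lies in every largest $C_4$-free subgraph.

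**Lemma 2 ([4]).** *For every graph $\Gamma$ and every $t>0$, the variable $Z=\mathrm{ex}(\Gamma_p,C_4)$ satisfies*
$$\mathbb P(Z\ge\mathbb EZ+t)\le\exp\left(-\frac{t^2}{2\,\mathbb EZ+2t/3}\right).$$

The third is the Karp–Sipser formula. It holds for random bipartite graphs because, by the theorem of Bordenave, Lelarge and Salez, the limiting matching ratio depends only on the local weak limit. Put
$$\mu(w)=1-(1+w/2)e^{-w}.$$

**Lemma 3 ([14, 3]).** *Let $0<w\le1$. If $b\to\infty$ and $pb\to we^w$, then $\mathbb E\,\nu((K_{b,b})_p)=(2\mu(w)+o(1))\,b$.*

The derivative of $\mu(w)/\sqrt{we^w}$ has the sign of $3w+2-2e^w$. Since $\mu(\theta)=\theta e^{-\theta}$, we have
$$\max_{w>0}\frac{\mu(w)}{\sqrt{we^w}}=\frac{\mu(\theta)}{\sqrt{\theta e^\theta}}=\alpha.\tag{3}$$

## 3 Proof of Theorem 1

Let $p=p(n)\le1$ satisfy $pn^{1/3}/\log^4n\to\infty$, and put
$$L=\sqrt{n/p},\qquad M=\sqrt p\,n^{3/2}.$$
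We will repeatedly use
$$n=pL^2,\qquad M=pnL=p^2L^3,\qquad p^2L\to\infty,\qquad n^{4/3}\log^2n=o(M).$$
Lemmas 4–8 lead to the bound $\mathrm{ex}(G(n,p),C_4)\le\kappa(p)n^{3/2}+o(M)$. Lemmas 9–11 estimate $\kappa(p)$. We start with an unweighted count of cherries.

**Lemma 4.** *Let $\Gamma$ be a graph on $[n]$, and let $P$ be a set of cherries with at most $t$ exceptional four-cycles. Let $Y\subseteq[n]$ and $g=\lfloor\frac1{2n}\sum_{y\in Y}d_y\rfloor$. Then*
$$n\binom g2\le|P|+|Y|^2+|Y|\sqrt{2g|P|+4t}.$$

*Proof.* We may assume $g\ge2$. For every vertex $u$, choose $\lfloor|N(u)\cap Y|/g\rfloor$ disjoint $g$-subsets of $N(u)\cap Y$. At least $n$ subsets are chosen in total. Call a cherry $xuy$ *admissible* if it is not in $P$ and $x,y$ lie in the same subset chosen for $u$. The number $A$ of admissible cherries is at least $n\binom g2-|P|$, so we may assume $A\ge|Y|^2$.

By convexity, there are at least $A^2/(2|Y|^2)$ pairs $\{xuy,xvy\}$ of admissible cherries with the same ends. Each pair forms a four-cycle, and at most $2t$ pairs form an exceptional one. For any other pair, $uxv$ or $uyv$ belongs to $P$, and this cherry leaves at most $g$ choices for the fourth vertex. Hence $A^2/(2|Y|^2)\le g|P|+2t$. ∎

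Call a graph on $[n]$ *$D$-tame* if its maximum degree is at most $DL$ and it has a set $P$ of cherries such that:

- $|P|\le DL^3$;
- every edge lies in at most $D/p$ members of $P$;
- at most $DL^3/p^2$ four-cycles are exceptional.

For fixed $D$, the last quantity is $o(L^4)$. The next lemma places every $C_4$-free graph in a nearly tame container. The iteration and the weighting by $p^{e(S)}$ follow Morris and Saxton [16].

**Lemma 5.** *For every $\varepsilon>0$ there is $D\ge1$ such that, for large $n$, there is a family $\mathcal P$ of pairs $(S,\Gamma)$ of edge-disjoint graphs on $[n]$ with the following properties.*

*(a) Every $C_4$-free graph $G$ on $[n]$ satisfies $S\subseteq G\subseteq S\cup\Gamma$ for some $(S,\Gamma)\in\mathcal P$.*

*(b) Each $S$ has at most $\varepsilon M$ edges, and $\sum_{(S,\Gamma)\in\mathcal P}p^{e(S)}\le e^{\varepsilon M}$.*

*(c) Each $\Gamma$ can be made $D$-tame by deleting at most $\varepsilon nL$ edges.*

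*Proof.* Consider a graph $f(S)$ from Lemma 1, with $m$ edges, and let $P$ be the set of cherries in $\mathcal C$. Any other member of $\mathcal C$ that lies in a four-cycle spans all four of its vertices. So, with $t$ the number of exceptional four-cycles,
$$|P|\le m/q,\qquad t\le3m/q^3.\tag{4}$$
If $m\ge4n$, Lemma 4 with $Y=[n]$ gives
$$\frac{m^2}{8n}\le\frac mq+n^2+n\sqrt{\frac{2m^2}{nq}+\frac{12m}{q^3}}.$$
Consequently, for an absolute constant $C\ge1$,
$$m\le C\max\{n^{3/2}q^{-1/2},\ n^{4/3}q^{-1}\}.\tag{5}$$

Let $K$ be a large constant. Put $m_i=2^{-i}n^2$ and $k_i=m_i/(nL)$, and let $\ell$ be the first index with $k_\ell\le K$. For $1\le i\le\ell$, put
$$q_i=\frac{C^2p}{k_i^2}+\frac{Cn^{4/3}}{m_i}.$$
For large $K$ and $n$ we have $\ell\ge1$ and $q_i\le1/128$. With $q=q_i$, the right side of (5) is at most $m_i$.

Given a $C_4$-free graph $G$, start with $\Gamma_0=K_n$. At step $i$, apply Lemma 1 to $\Gamma_{i-1}$ and $q_i$. Choose $S_i$ with $S_i\subseteq G\cap\Gamma_{i-1}\subseteq f(S_i)$, and set $\Gamma_i=f(S_i)\setminus S_i$. Then $\Gamma_i$ is determined by $S_1,\dots,S_i$, and
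$$e(f(S_i))\le m_i,\qquad e(S_i)\le\tau_i:=256\left(C^2M/k_i+Cn^{4/3}\right).$$
Let $\mathcal P$ consist of the resulting pairs $(S_1\cup\dots\cup S_\ell,\Gamma_\ell)$. This gives (a).

For (b), put $x=\tau_i/(\tau_i+pm_{i-1})$. Given $S_1,\dots,S_{i-1}$, we have
$$\sum_{S_i}p^{e(S_i)}\le x^{-\tau_i}e^{xpm_{i-1}}\le\exp\left(\tau_i\bigl(1+\log(1+2k_i^2)\bigr)\right),$$
because $pm_{i-1}=2k_iM$ and $\tau_i\ge M/k_i$. The numbers $k_i$ halve at each step and lie in $(K/2,n]$. Hence
$$\sum_{i=1}^\ell\tau_i\bigl(1+\log(1+2k_i^2)\bigr)=O\left(\frac{\log K}{K}M+n^{4/3}\log^2n\right).$$
This is at most $\varepsilon M$ for large $K$ and $n$. The graphs $S_i$ are edge-disjoint, so (b) follows.

For (c), note that $e(f(S_\ell))\le KnL$ and $q_\ell\ge p/K^2$. By (4), $\Gamma=\Gamma_\ell$ has a set $P$ of at most $K^3L^3$ cherries with at most $3K^7L^3/p^2$ exceptional four-cycles. Let $D\ge3K^7$, and let $Y$ be the set of vertices of degree greater than $DL$. Then $|Y|\le2Kn/D$, and the number $g$ in Lemma 4 is at most $KL$. That lemma gives
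$$\binom g2\le\left(\frac{6K^3}{D}+o(1)\right)L^2.$$
At most $2n(g+1)$ edges meet $Y$, and at most $2K^3nL/D$ edges lie in more than $D/p$ members of $P$. For large $D$, these two numbers sum to at most $\varepsilon nL$. Deleting all these edges proves (c). ∎

We next show that repeated paths in a tame graph are explained by partitions of its neighbourhoods. For $x\ne y$, let $W(x,y)$ be the set of common neighbours $u$ of $x$ and $y$ with $xuy\notin P$. Suppose that each $N(x)$ has been partitioned into *classes*. Call a pair $\{u,v\}$ *linked* if $u$ and $v$ lie in the same class of some $N(x)$. Call a quadruple $(x,y,u,v)$ *bad* if $u,v\in W(x,y)$ lie in different classes of $N(x)$.

**Lemma 6.** *Fix $D\ge1$ and $\eta>0$. For large $n$, the neighbourhoods of every $D$-tame graph can be partitioned so that there are at most $\eta M$ linked pairs and at most $\eta L^4$ bad quadruples.*

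*Proof.* Fix a small $\rho>0$. In this proof, constants in $O(\cdot)$ depend only on $D$, while $o(\cdot)$ may also depend on $\rho$.

For $u\ne v$, let $c(u,v)$ count the cherries in $P$ with ends $u,v$, and let $\bar c(u,v)$ count the other cherries with these ends. Put
$$r(u,v)=\max\{\bar c(u,v)-3D/p,\ 0\}.$$
Given a cherry $uxv\notin P$, at most $2D/p$ vertices $y$ satisfy $xuy\in P$ or $xvy\in P$. So at least $r(u,v)^2/2$ exceptional four-cycles have $u,v$ as opposite vertices. Therefore
$$\bar c(u,v)\le3D/p+r(u,v),\qquad\sum_{u\ne v}r(u,v)^2=o(L^4).\tag{6}$$

The intervals $[\delta^3L,\delta L)$ with $\delta=\rho^{3^i}$ and $0\le i\le D/\rho$ are disjoint. We may therefore fix one such $\delta$ for which at most $\rho L^3$ cherries $uxv\in P$ have $c(u,v)\in[\delta^3L,\delta L)$.

Let $T$ be the graph of pairs $uv$ with $c(u,v)\ge\delta L$. Since $\sum_vc(u,v)\le D^2L/p$, its maximum degree is at most $\Delta=D^2/(\delta p)$. Let $T_x$ be the graph on $N(x)$ formed by the pairs $uv\in T$ with $uxv\in P$. Its maximum degree is at most $D/p$.

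We claim that adjacency in the graphs $T_x$ is nearly transitive. Let $\Lambda$ count the tuples $(x,u,z,v)$ with $u\ne v$, $uz,zv\in T_x$ and $uv\notin T_x$. There are three kinds of such tuples.

- If $uxv\notin P$, then by (6) and Cauchy–Schwarz the number of tuples is at most
$$\sum_z\sum_{\substack{u,v\in N_T(z)\\u\ne v}}\bar c(u,v)\le\frac{3Dn\Delta^2}{p}+\Bigl(n\Delta^3\sum_{u\ne v}r(u,v)^2\Bigr)^{1/2}=o(L^3/p).$$
- If $uxv\in P$ and $c(u,v)<\delta^3L$, the number is at most $n\Delta^2\delta^3L\le D^4\rho L^3/p$.
- If $uxv\in P$ and $\delta^3L\le c(u,v)<\delta L$, the number is at most $2\rho L^3\cdot D/p$, by the choice of $\delta$.

Thus $\Lambda=O(\rho L^3/p)$.

We build the partitions by Broder's minimum-label method [5]. Give the vertices independent uniform labels in $[0,1]$. Let $B_x(u)$ be the closed neighbourhood of $u$ in $T_x$. The *anchor* of $u$ at $x$ is the vertex of $B_x(u)$ with the smallest label, provided that this label is at most $p/\rho$. Vertices of $N(x)$ with the same anchor form a class, and vertices with no anchor form singleton classes.

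Call an edge $uv$ of $T_x$ *split* if $u,v$ lie in different classes of $N(x)$. If $|B_x(u)|\ge\sqrt\rho/p$, this has probability at most
$$\frac{|B_x(u)\triangle B_x(v)|}{|B_x(u)\cup B_x(v)|}+e^{-1/\sqrt\rho}\le\frac p{\sqrt\rho}\,|B_x(u)\triangle B_x(v)|+\sqrt\rho.$$
The sizes of these symmetric differences, summed over all $x$ and all edges of $T_x$, total $\Lambda$. Also, over all $x$, at most $nDL\cdot\sqrt\rho/p=D\sqrt\rho L^3$ edges of $T_x$ have an end $u$ with $|B_x(u)|<\sqrt\rho/p$. So the expected total number of split edges is $O(\sqrt\rho L^3)$.

Every linked pair lies in the closed $T$-neighbourhood of a vertex with label at most $p/\rho$. The expected number of linked pairs is therefore at most $n(p/\rho)(\Delta+1)^2$. This is at most a constant times $L^2$, so it is $o(M)$. By Markov's inequality, we can fix labels for which both counts are at most three times their expectations.

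It remains to count bad quadruples $(x,y,u,v)$. In each of them, neither $xuy$ nor $xvy$ belongs to $P$.

- If neither $uxv$ nor $uyv$ is in $P$, the four-cycle is exceptional. This gives $o(L^4)$ quadruples.
- If exactly one is in $P$, the number is at most $2\sum_{u\ne v}c(u,v)\bar c(u,v)$. Since $\sum c(u,v)=O(L^3)$ and $\sum c(u,v)^2=O(L^4)$, this is $o(L^4)$ by (6) and Cauchy–Schwarz.
- If both are in $P$ and $uv\notin T$, the number is at most $2|P|\delta L=O(\rho L^4)$.
- If both are in $P$ and $uv\in T$, then $uv$ is a split edge of $T_x$. There are at most $DL$ choices for $y$, giving $O(\sqrt\rho L^4)$ quadruples.

Taking $\rho$ small enough completes the proof. ∎

We now carry out the weighted path count. Fix $0<\varepsilon<1/10$, let $\Gamma$ be $D$-tame, and take the partitions of Lemma 6 with $\eta=\varepsilon^5$. Regard each edge $xu$ as two directed edges $x\to u$ and $u\to x$. Let $U(x,u)$ be the class of $N(x)$ containing $u$, and define
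$$h(x,u)=\max\{|U(x,u)|,\ \varepsilon^2/p\}^{-1/2},\qquad s(\Gamma)=\sum_{x\to u}h(x,u).$$

**Lemma 7.** *For large $n$, we have $s(\Gamma)\le(1+\varepsilon)n^{3/2}$.*

*Proof.* Give each walk $(x,u,y)$ the weight $h(x,u)h(y,u)$, and let $Q$ be the total weight. By convexity,
$$Q=\sum_u\Bigl(\sum_{x\in N(u)}h(x,u)\Bigr)^2\ge\frac{s(\Gamma)^2}{n}.\tag{7}$$

There are $O(L^3)$ walks with $x=y$ or $xuy\in P$. Each has weight at most $p/\varepsilon^2$, so together they contribute $o(n^2)$. Applying AM–GM to the other walks and using $W(x,y)=W(y,x)$, we get
$$Q\le\sum_{x\ne y}\ \sum_{u\in W(x,y)}h(x,u)^2+o(n^2).$$

Fix $x\ne y$, and let $U_1,U_2,\dots$ be the classes of $N(x)$. The inner sum equals $\sum_i\beta_i$, where
$$\beta_i=\frac{|U_i\cap W(x,y)|}{\max\{|U_i|,\ \varepsilon^2/p\}}\in[0,1].$$
Bonferroni's inequality gives $\sum_i\beta_i\le1+\sum_{i<j}\beta_i\beta_j$. The last sum is at most $p^2/\varepsilon^4$ times the number of bad quadruples beginning with $x,y$. Hence
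$$Q\le n^2+\frac{p^2}{\varepsilon^4}\,\varepsilon^5L^4+o(n^2)\le(1+2\varepsilon)n^2.$$
Comparing this with (7) proves the lemma. ∎

This inequality turns the problem inside a container into a question about matchings.

**Lemma 8.** *Fix $D\ge1$ and $0<\varepsilon<1/10$. For large $n$, every $D$-tame graph $\Gamma$ satisfies*
$$\mathbb E\,\mathrm{ex}(\Gamma_p,C_4)\le\kappa(p)n^{3/2}+4\varepsilon M.$$

*Proof.* Call a class *large* if it has at least $\varepsilon^2/p$ elements. Define a graph $F$ whose vertices are the pairs $(x,U)$ with $U$ a large class of $N(x)$. For each edge $xu$ of $\Gamma$ with both $U(x,u)$ and $U(u,x)$ large, join $(x,U(x,u))$ to $(u,U(u,x))$. This identifies the edges of $F$ with a subset of the edges of $\Gamma$.

The degree of $(x,U)$ is at most $|U|$, and $\sqrt{|U|}=\sum_{u\in U}h(x,u)$. So $\sigma(F)\le s(\Gamma)$. Every edge of $\Gamma$ outside $F$ has a direction of weight $\sqrt p/\varepsilon$. By Lemma 7, there are at most $2\varepsilon M/p$ such edges.

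Let $G\subseteq\Gamma_p$ be $C_4$-free. Each linked pair is the pair of ends of at most one cherry of $G$. Delete one edge from each such cherry, which removes at most $\varepsilon^5M$ edges. Now every vertex $x$ has at most one neighbour in each class of $N(x)$. The remaining edges that belong to $F$ therefore form a matching in $F_p$. Thus
$$\mathbb E\,\mathrm{ex}(\Gamma_p,C_4)\le\kappa(p)s(\Gamma)+2\varepsilon M+\varepsilon^5M.$$
The result follows from Lemma 7 and $\kappa(p)\le\sqrt p/2$. ∎

We turn to $\kappa(p)$. The next three lemmas do not involve $n$.

**Lemma 9.** *If $1/2\le p\le1$, then $\kappa(p)\le p/2$.*

*Proof.* Keeping each edge of $F_p$ with probability $1/(2p)$ shows that $\mathbb E\,\nu(F_p)\le2p\,\mathbb E\,\nu(F_{1/2})$. So it suffices to treat $p=1/2$. We may assume that $F$ has no isolated vertices.

Let $\ell_v$ be the number of leaves of $F_{1/2}$ whose neighbour is $v$. A matching covers at most one of them, so
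$$2\,\mathbb E\,\nu(F_{1/2})\le\sum_v\left(1-2^{-d_v}-\mathbb E\max\{\ell_v-1,0\}\right).\tag{8}$$

For $u\in N(v)$, the event that $u$ is such a leaf has probability $2^{-d_u}$. These events are increasing in the edges at $v$ and decreasing in all other edges. By Harris's inequality, $\mathbb P(\ell_v=0)\ge\prod_{u\in N(v)}(1-2^{-d_u})$.

Put $y_u=\min\{1/4,2^{-d_u}\}$. The function $\sum y_u+\prod(1-y_u)$ is nondecreasing in each variable on $[0,1]$. Hence
$$\begin{aligned}\mathbb E\max\{\ell_v-1,0\}&=\mathbb E\ell_v-1+\mathbb P(\ell_v=0)\\&\ge\sum_{u\in N(v)}y_u-1+\prod_{u\in N(v)}(1-y_u)\ \ge\ \frac14\sum_{u\in N(v)}y_u-\frac1{16}.\end{aligned}$$
The last inequality is affine in each $y_u$, so it is enough to check it for $y_u\in\{0,1/4\}$. It then reads $(3/4)^j+3j/16\ge15/16$ for an integer $j\ge0$. This holds because the left side is convex in $j$, with equality at $j=1$ and $j=2$.

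Substituting into (8) and exchanging the order of summation gives
$$2\,\mathbb E\,\nu(F_{1/2})\le\sum_v\left(\frac{17}{16}-2^{-d_v}-\frac{d_vy_v}{4}\right).$$
For $d_v=1,2,3,4$, the summand is $1/2$, $11/16$, $27/32$, $15/16$, respectively. For $d_v\ge5$, it is less than $17/16<\sqrt5/2$. In every case it is at most $\sqrt{d_v}/2$. ∎

For small $p$ we use an interpolation argument. The initial random set in the proof is a form of the pinning used for ranks of sparse random matrices; see [8]. Put $\psi(z)=1-z+z\log z$. Concavity of $1-e^{-x}$ gives
$$1-e^{-x}\le\psi(z)+zx\qquad(x\ge0,\ 0<z\le1).\tag{9}$$

**Lemma 10.** *Let $0<p<1$, let $F$ have $k$ vertices and maximum degree at most $16/p$, and let $z_v\in(0,1]$ for each vertex $v$. Then, with an absolute implied constant,*
$$\mathbb E\,\nu(F_p)\le\sum_v\psi(z_v)+p\sum_{uv\in E(F)}z_uz_v+O(p^{1/3}k).$$

*Proof.* Let $V(F)=[k]$ and $V_i=\{i+1,\dots,k\}$. Let $R_0$ contain each vertex with probability $p^{1/3}$. For $i\ge1$, let $R_i$ contain each vertex of $N(i)\cap V_i$ with probability $pz_i$. All these choices are independent of one another and of $F_p$. Put $S_i=R_0\cup\dots\cup R_i$, and for $S\subseteq[k]$ define
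$$f_i(S)=|S\cap V_i|+\nu\bigl(F_p[V_i\setminus S]\bigr).$$
Then $f_0(S_0)\ge\nu(F_p)$ and $f_k(S_k)=0$.

Let $A_i(S)$ be the set of vertices of $F_p[V_i\setminus S]$ missed by some maximum matching of that graph. Put
$$X_i=p\,|N(i)\cap A_i(S_{i-1})|,\qquad Y_i=p\sum_{u\in N(i),\,u<i}z_u.$$

The difference $f_{i-1}(S_{i-1})-f_i(S_{i-1})$ equals $1$ if $i\in S_{i-1}$ or if $i$ has an $F_p$-neighbour in $A_i(S_{i-1})$. Otherwise it equals $0$. The set $A_i(S_{i-1})$, the event $i\in S_{i-1}$, and the edges at $i$ are independent. So, given $A_i(S_{i-1})$, the difference is $0$ with probability
$$(1-p^{1/3})(1-p)^{X_i/p}\prod_{u\in N(i),\,u<i}(1-pz_u)\ge e^{-X_i-Y_i}-O(p^{1/3}).$$
Here we used $e^{-x}-(1-x)\le x^2/2$ for at most $16/p$ factors. By (9),
$$\mathbb E\bigl[f_{i-1}(S_{i-1})-f_i(S_{i-1})\bigr]\le\psi(z_i)+z_iY_i+z_i\mathbb EX_i+O(p^{1/3}).\tag{10}$$

For $u\in V_i$, the difference $f_i(S\cup\{u\})-f_i(S)$ is the indicator of $u\in A_i(S)$. Adding the elements of $R_i$ in increasing order therefore gives
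$$\mathbb E\bigl[f_i(S_i)-f_i(S_{i-1})\bigr]=pz_i\sum_{u\in N(i)\cap V_i}\mathbb P\bigl(u\in A_i(S^u)\bigr),$$
where $S^u=S_{i-1}\cup\{v\in R_i:v<u\}$.

Both $S^u$ and $S_{i-1}$ have product distributions and are independent of $F_p$. Their inclusion probabilities differ at no more than $16/p$ vertices. At such a vertex, a probability $\pi\ge p^{1/3}$ becomes $\pi'=\pi+pz_i(1-\pi)$. This contributes at most
$$\frac{(\pi'-\pi)^2}{\pi(1-\pi)}\le p^{5/3}$$
to the relative entropy. By Pinsker's inequality, the two distributions are at total variation distance $O(p^{1/3})$. It follows that
$$\mathbb E\bigl[f_i(S_i)-f_i(S_{i-1})\bigr]\ge z_i\mathbb EX_i-O(p^{1/3}).\tag{11}$$
Subtracting (11) from (10) and summing over $i$ proves the lemma. ∎

To apply Lemma 10 we need bounds on the degrees. As in [10], we get them from an induced subgraph that maximizes a potential.

**Lemma 11.** *As $p\to0$, we have $\kappa(p)\le(\alpha+o(1))\sqrt p$.*

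*Proof.* Fix $\varepsilon>0$ and put
$$\Psi(F)=\mathbb E\,\nu(F_p)-(\alpha+\varepsilon)\sqrt p\,\sigma(F).$$
Suppose that $\Psi(F)>0$. Replace $F$ by an induced subgraph maximizing $\Psi$, and discard its isolated vertices. Deleting a vertex $v$ lowers $\mathbb E\,\nu(F_p)$ by at most $\min\{1,pd_v\}$ and lowers $\sigma(F)$ by at least $\sqrt{d_v}$. Since $\alpha>1/4$, maximality gives $\min\{1,pd_v\}\ge\sqrt{pd_v}/4$. Thus $1/16\le pd_v\le16$ for all $v$, and $|V(F)|\le4\sqrt p\,\sigma(F)$.

Define $w_v>0$ by $w_ve^{w_v}=pd_v$, and put $z_v=e^{-w_v}$. By AM–GM on each edge and then (3),
$$\sum_v\psi(z_v)+p\sum_{uv\in E(F)}z_uz_v\le\sum_v\left(\psi(z_v)+\frac{pd_vz_v^2}{2}\right)=\sum_v\mu(w_v)\le\alpha\sqrt p\,\sigma(F).$$
Lemma 10 now gives $\mathbb E\,\nu(F_p)\le(\alpha+O(p^{1/3}))\sqrt p\,\sigma(F)$. For small $p$, this contradicts $\Psi(F)>0$. ∎

*Proof of Theorem 1.* We first prove the upper bounds. Fix $0<\varepsilon<1/10$, and take the family $\mathcal P$ of Lemma 5 with $\varepsilon^2/4$ in place of $\varepsilon$. For $(S,\Gamma)\in\mathcal P$, let $Z_\Gamma=\mathrm{ex}(\Gamma\cap G(n,p),C_4)$. Lemma 5(c) and Lemma 8 give
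$$\mathbb EZ_\Gamma\le\kappa(p)n^{3/2}+5\varepsilon M\le M.$$
By Lemma 2, the event $Z_\Gamma\ge\kappa(p)n^{3/2}+6\varepsilon M$ has probability at most $e^{-\varepsilon^2M/3}$. It is independent of the event $S\subseteq G(n,p)$, because $S$ and $\Gamma$ are edge-disjoint. So the probability that both events occur for some pair is at most
$$\sum_{(S,\Gamma)\in\mathcal P}p^{e(S)}e^{-\varepsilon^2M/3}\le e^{-\varepsilon^2M/12}=o(1).$$
By Lemma 5(a) and (b), w.h.p.
$$\mathrm{ex}(G(n,p),C_4)\le\kappa(p)n^{3/2}+7\varepsilon M.\tag{12}$$
Since $\varepsilon$ is arbitrary, Lemmas 9 and 11 give the upper bounds in (a) and (b).

For the lower bounds we optimize the construction of Morris and Saxton [16]. Let $b=1$ in case (a) and $b=\lceil\theta e^\theta/p\rceil$ in case (b). Take an extremal $C_4$-free graph $H$ on $\lfloor n/b\rfloor$ vertices, and replace its vertices by disjoint $b$-subsets of $[n]$. For each edge of $H$, choose a maximum matching of $G(n,p)$ between the two corresponding subsets. In the union of these matchings, no vertex has two neighbours in one subset. A four-cycle in the union would therefore project to a four-cycle of $H$, so the union is $C_4$-free.

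The sizes of the matchings are independent, lie in $[0,b]$, and have mean $\Omega(b)$. By (1) and Chebyshev's inequality, w.h.p.
$$\mathrm{ex}(G(n,p),C_4)\ge(1-o(1))\,\frac{\mathbb E\,\nu((K_{b,b})_p)}{2b^{3/2}}\,n^{3/2}.\tag{13}$$
In case (a), the fraction equals $p/2$. In case (b), Lemma 3 applies because $\theta<1$, and by (3) the fraction is $(\alpha+o(1))\sqrt p$. This completes the proof. ∎

## 4 Conclusions

We have determined $\mathrm{ex}(G(n,p),C_4)$ asymptotically for $p\ge1/2$ and for $n^{-1/3}\log^4n\ll p\ll1$. In particular, intersecting $G(n,1/2)$ with one fixed extremal $C_4$-free graph is asymptotically optimal.

For fixed $p<1/2$, the bounds (12) and (13) still hold, the latter for every fixed $b$, but we have not shown that they meet. The formula in Theorem 1(a) cannot extend much further, since $b=2$ beats $b=1$ for $p\le0.44$. The remaining cases would follow if the supremum defining $\kappa(p)$ were always attained by a balanced complete bipartite graph. We leave this as an open question.
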